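# Exponent gap and continuous loss of domain-wall tension in the two-dimensional random-bond Ising model at $T=0$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study ground-state domain walls in the frustrated random-bond Ising model on an $L\times L$ square lattice. For every bond distribution with at most Gaussian tails we prove an alternative. Either the energy and the length of the wall both grow linearly with $L$, or its energy is $O(L^{1-\alpha})$ with a universal $\alpha>0$. For the two distributions that Melchert and Hartmann used to study the ferromagnet to spin-glass transition, we show that the phase of positive wall tension is open. Throughout this phase the fractal dimension of the wall is exactly one. At its boundary the tension vanishes continuously, at least as fast as a power law, and the stiffness exponent drops by at least $\alpha$. The proofs use a finite-size criterion derived from the dual of the matching problem and require neither weak frustration nor symmetric disorder.

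## I. Introduction

The ground states of a two-dimensional Ising magnet lose their ferromagnetic (FM) order when enough antiferromagnetic bonds are added. A standard probe of this transition to a spin glass (SG) is the domain wall (DW) created by switching from periodic to antiperiodic boundary conditions [1]. Its energy $\delta E$ and length $l$ define exponents through $\langle|\delta E|\rangle\sim L^{\theta_1}$, $(\mathrm{Var}\,\delta E)^{1/2}\sim L^{\theta_2}$ and $\langle l\rangle\sim L^{d_{\rm f}}$.

Melchert and Hartmann [2] followed these exponents across the transition numerically, for $L\le512$. They found $\theta_{1,2}\approx-0.28$ and $d_{\rm f}\approx1.275$ in the SG phase, in line with the conjectured relation $d_{\rm f}-1=3/[4(3+\theta)]$ [3]. At the critical point they found $\theta_{1,2}\approx0.16$ and $d_{\rm f}\approx1.22$, and on the FM side $0.96\le\theta_1\le1.06$ and $1.01\le d_{\rm f}\le1.09$. For symmetric Gaussian bonds the estimates have since been sharpened to $\theta=-0.2793(3)$ and $d_{\rm f}=1.27319(9)$ [4]. Recently the critical value $\theta\approx0.15$ was linked to an infinite-randomness fixed point by renormalization arguments and simulations [5].

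The rigorous results known to us do not reach this transition. Peierls arguments give order when negative bonds are rare [6], and gauge arguments restrict where order can occur [7]. The bound $\theta\le1/2$ [8] uses the symmetry $J\to-J$. Recent theorems on the shape of the phase boundary concern mean-field models and a decorated lattice [9]. For nonnegative bonds, DWs are geodesics of first-passage percolation and the tension is continuous in the distribution [10], but frustration destroys the monotonicity behind that theory.

Here we treat all strengths of frustration at once. We call the system *stiff* if its DW tension is positive. To summarize, $\theta_1=d_{\rm f}=1$ holds exactly in the whole stiff phase. Everywhere else, including the boundary of that phase, $\theta_1,\theta_2\le1-\alpha$. The tension tends to zero at the boundary, so a first-order loss of stiffness is excluded. We do not derive the values of the SG exponents.

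Our tools are the Edmonds–Johnson duality [11], brought to spin glasses in Ref. [12], and a strategy from quantitative homogenization [13]: if a subadditive quantity barely changes over many scales, its optimizers are almost flat.

In Sec. II we introduce the model and the subadditive quantity. Section III contains the theorems and their proofs, and Sec. IV a summary.

## II. Model and Method

### A. Ground states on the dual lattice

We consider $H=-\sum_{\langle ij\rangle}J_{ij}\sigma_i\sigma_j$ for $L\times L$ spins, periodic in the horizontal and free in the vertical direction. The bonds are independent copies of a variable $J\not\equiv0$ with $\|J\|<\infty$, where
$$\|X\|=\sup_{n\ge4}2n^{-1/2}\langle|X|^n\rangle^{1/n}$$
is the sub-Gaussian norm. This covers the $\pm J$ model and both models of Ref. [2]:

- **Model I:** $J=1$ with probability $\rho$, and $J$ is standard Gaussian otherwise.
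- **Model II:** $J$ is Gaussian with mean $\mu\ge0$ and unit variance.

We use standard properties of this norm [14]. The constant $1$ has norm $1$. If $N$ variables have norm at most $1$, their maximum has norm at most $N^{1/4}$. If they are also independent and centered, their mean has norm at most $CN^{-1/2}$. Moreover, $\langle e^{\lambda|X|}\rangle$ is bounded in terms of $\lambda\|X\|$. The letters $c,C$ denote positive universal constants, while $\kappa,c',C'$ may depend on the distribution.

The dual lattice is the cylinder $G=\mathbb Z_L\times\{0,\dots,L\}$. Each edge carries the bond that it crosses, and the edges within rows $0$ and $L$ carry $J_e=0$. A *state* is an edge set $F$, with cost $J(F)=\sum_{e\in F}J_e$. Its *defects* $\partial F$ are its vertices of odd degree. We write $+$ for the symmetric difference of sets. Then
$$J(F+A)=J(F)+w^F(A),$$
where $w^F_e=-J_e$ on $F$ and $w^F_e=J_e$ elsewhere.

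Let $o=(0,0)$ and $o'=(0,L)$. Let $F_p$ minimize the cost subject to $\partial F=\emptyset$, and $F_{ap}$ subject to $\partial F=\{o,o'\}$. These are the contours of the periodic and antiperiodic ground states, and $\delta E=2J(F_{ap})-2J(F_p)$.

We break ties by minimizing $\sum_{e\in F}\zeta_e$, with auxiliary i.i.d. continuous variables $\zeta_e$. The difference of two minimizers then contains no cycle, since reversing it would improve one of them. Hence $F_p+F_{ap}$ is a path from $o$ to $o'$. This is the DW, and $l\ge L$ is the number of bonds it crosses. The tension is
$$\tau=\limsup_{L\to\infty}\langle|\delta E|\rangle/L .$$
Distances $d(x,z)$ use the maximum norm, and $|\cdot|$ is the Euclidean norm. The scales $s,S,r,a,R$ are powers of two.

### B. Cut packings

Edge weights $w$ on a connected graph are *conservative* if no cycle has negative weight. A *packing* of $w$ is a family of cuts $\gamma$ with masses $y_\gamma\ge0$ and two properties. Each cut contains at most one negative edge. The mass through an edge $e$ is at most $|w_e|$, with equality if $w_e<0$.

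Conservative weights have a packing. Indeed, let $T$ be the set of odd vertices of the negative edges. These edges minimize $|w|(A)$ among all $A$ with $\partial A=T$. By the Edmonds–Johnson theorem [11], the minimum equals the largest mass of cuts, each splitting $T$ into two odd parts, that fits under the capacities $|w_e|$. Every such cut contains a negative edge, so equality forces both properties.

For a vertex set $V$ of even size, let $D(V)$ be the mass of the cuts that split $V$ into odd parts, and write $D(x,z)$ for a pair. Then
$$D(V+V')\le D(V)+D(V'),\qquad w(A)\ge-D(\partial A).\tag{1}$$
For the second inequality, bound $w(A)$ from below by summing, over the cuts, $y_\gamma$ times the number of nonnegative minus negative edges in $A\cap\gamma$. This difference is at least $0$ if $|A\cap\gamma|$ is even, and at least $-1$ otherwise.

In particular, weights that have a packing are conservative. Packings restrict to connected subgraphs, and splitting cuts into minimal cuts does not decrease $D$.

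### C. A subadditive measure of stiffness

Let $B$ be a square of the dual lattice, $F$ a state on $B$, and $\phi$ a real function on its vertices. We call $(F,\phi)$ *admissible* if $F$ has no defect in the interior of $B$ and $w^F_e-|\nabla_e\phi|$ is conservative on $B$. Thus $F$ is a ground state for some boundary condition, with room to spare.

Let $v_B(\phi)$ be the gradient of $\phi$ averaged over the cells of $B$. Within a cell, each component is the mean over the two parallel edges. Define
$$U(B)=\max|v_B(\phi)|,\qquad M_p(B)=\max\,p\cdot v_B(\phi),$$
with maxima over admissible pairs. For a single cell, $U=\frac12\sum_e|J_e|$. For squares of side $s$ put
$$u_s=\|U\|,\qquad m_s=\max_{|p|=1}\langle M_p\rangle\le u_s .$$

Admissibility passes to subsquares. So if $B$ has side $Ks$, then $U(B)$ and $M_p(B)$ are at most their averages over the $K^2$ subsquares of side $s$. Hence $u_s$ is nonincreasing. Moreover,
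$$U(B)\le m_s+Z,\qquad\|Z\|\le CK^{-1/2}u_s.\tag{2}$$
To see this, take $K$ equally spaced directions $p$, so that $U(B)\le\max_pM_p(B)+CU(B)/K$. Subsquares of one checkerboard color are independent. Each of the $K$ averages therefore deviates from its mean by at most $Cu_s/K$ in norm, and taking the maximum costs a factor $K^{1/4}$.

Next we show that $U$ controls packings. We draw a minimal cut of $B$ as a simple curve through cell centers and edge midpoints. It is either closed or ends on the border of $B$. Two families of curves will occur.

1. A packing of $w^F-|\nabla\phi|$ by minimal cuts, where $F$ may have interior defects. The *marks* of a curve are all these defects and the midpoint of its negative edge, if it has one.
2. The level curves of an admissible $\phi$. These are the cuts around the sets $\{\phi>h\}$, with mass $dh$, split into minimal cuts. They have no marks, and $D(x,z)\ge|\phi(x)-\phi(z)|$.

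Let $b$ be a closed dyadic subsquare of side $s$. A *chord* is an arc in which a curve traverses $b$. The *load* $\Lambda(b)$ is $s^{-2}$ times the mass-weighted sum of the Euclidean end-to-end lengths of the chords, taken over curves with no mark in $b$.

**Lemma 1.** *For both families, $\Lambda(b)\le2U(b)$. For the first family, if $b$ contains no interior defect of $B$,*
$$|v_b(\phi)|^2+\tfrac14\Lambda(b)^2\le U(b)^2.\tag{3}$$

*Proof.* For the indicator function of one side of a chord, $s^2v_b$ is the end-to-end vector turned by a right angle, as one checks cell by cell. Let $\psi$ be the sum of these indicators over the counted chords, with coefficients $\pm y_\gamma$. Aligning the signs along the better coordinate axis gives $|v_b(\psi)|\ge\Lambda(b)/2$.

For level curves, $|\nabla\psi|\le|\nabla\phi|$, so $(F,\psi)$ is admissible on $b$.

For the first family, $\Lambda(b)=0$ if $b$ contains an interior defect. Otherwise, the uncounted curves form a packing of $w^F-|\nabla\phi|-|\nabla\psi|$ on $b$. Both pairs $(F,\phi\pm\psi)$ are then admissible, and the parallelogram identity gives (3). ∎

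Let $U_s^*$ and $\Lambda_s^*$ be the maxima over dyadic subsquares of side $s$. For a given scale $r$, set $\Theta=\sum_{s\le r}sU_s^*$.

**Lemma 2.** *Let $B$ have side at least $64r$, and let any interior defects be at least $64r$ apart. For both families and all $x,z\in B$,*
$$D(x,z)\le C\,[\Theta+d(x,z)\Lambda_r^*].\tag{4}$$

*Proof.* Consider a curve of diameter at least $32s$, with $s\le r$. Follow it from any of its points $x'$ until it reaches distance $16s$.

At most two of its marks lie within $17s$ of $x'$. The $s$-squares containing them cover at most two intervals of distances from $x'$, each of length at most $2s$. Some subarc with ends at least $3s$ apart therefore avoids all marked squares. Discard its first and last incomplete chords. We are left with counted chords of total end-to-end length at least $s$, all within $17s$ of $x'$.

A curve separating $x$ from $z$ meets a fixed shortest lattice path between them. Sum the loads of the $r$-squares near this path. This shows that separating curves of diameter at least $32r$ have mass at most $C[r+d(x,z)]\Lambda_r^*$.

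A smaller curve cannot join opposite sides of $B$. One of its two sides thus lies in its bounding rectangle, which contains $x$ or $z$. For diameters in $[32s,64s)$, sum the loads of the boundedly many $s$-squares near $x$ and $z$. This bounds the mass by $Cs\Lambda_s^*$.

Finally, a separating curve of diameter below $32$ crosses one of boundedly many edges. Each carries mass at most $|J_e|+|\nabla_e\phi|\le4U_1^*$. Adding the contributions and using Lemma 1 gives (4). ∎

## III. Results

**Theorem 1.** *There are universal constants $\alpha,c,C>0$ with the following properties.*

*(a) For all $L$, $\ \|\delta E\|\le C(\tau L+\|J\|L^{1-\alpha})$.*

*(b) If $\tau>0$, there are $\kappa>0$ and nonrandom signs $\chi_L$, equal to $+1$ for even $L$, such that for all large $L$*
$$\Pr(\chi_L\,\delta E<c\tau L)\le e^{-\kappa L},\qquad L\le\langle l\rangle\le L/\kappa .$$

The signs are needed because the theorem includes antiferromagnets.

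**Theorem 2.** *Let $g=\rho$ in Model I and $g=\mu$ in Model II.*

*(a) The stiff phase $\{g:\tau(g)>0\}$ is open in the parameter range. It contains all $\rho$ near $1$ and all large $\mu$. It excludes $\rho\le1/2$ and $\mu\le0.67$.*

*(b) At each boundary point $g_{\rm c}$ one has $\tau(g_{\rm c})=0$, and $\tau(g)\le C'|g-g_{\rm c}|^\alpha$ nearby.*

*(c) Throughout the stiff phase, $\mathrm{Var}\,\delta E=O(L)$.*

We first show that slow decay of $u_s$ forces a finite-size criterion, and then that the criterion implies stiffness.

### A. A finite-size criterion to characterize the stiff phase

Let $Q_q(n)$ be the square with center $q$ and side $2n$. Take scales $a\ge64r$ and $R=K_0a$, and call $Q_q(8R)$ the *box* of $q$. In this box define
$$\Omega_q=C_1(\Theta+aU_r^*).$$
By Lemmas 1 and 2 we can fix a universal $C_1$ such that
$$D(x,z)\le\Omega_q\quad\text{if }d(x,z)\le2a.\tag{5}$$
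This holds for every packing of $w^F$ in the box, whenever the interior defects of $F$ are at least $a$ apart. We then fix a power of two $K_0\ge\max(8,40C_1)$.

Given an energy $t>0$, call $q$ *good* if $\Omega_q\le t$ and there is a state $F^q$ on $Q_q(4R)$ with these properties:

- It has no interior defects, and its weights are conservative.
- Every path has weight at least $-t$.
- Every path whose ends are at least $R$ apart has weight at least $5t$.

Otherwise $q$ is *bad*. Reversing cycles of zero weight preserves these properties, because an edge set with two odd vertices is a path plus cycles. So we can take $F^q$ optimal under cycle reversals, ties included. We select it by a translation-invariant rule from the variables in the box.

Put $X_q=0$ for good $q$, and $X_q=1+\Omega_q/t$ for bad $q$. The criterion reads
$$\langle e^{\lambda X_q}\rangle<2.\tag{6}$$

**Proposition 3.** *For every $\lambda>0$ there are $\alpha\in(0,1/4]$ and $S_0$, depending only on $\lambda$, with $S_0^\alpha\le2$ and the following property. Suppose that $S\ge S_0$ and*
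$$s^\alpha u_s\le S^\alpha u_S\quad\text{for all }s\le S.\tag{7}$$
*Then (6) holds for some $r,a,t$ with $t/R\ge u_S/40$.*

*Proof.* We choose powers of two, first $K_1$ large and then $K$ much larger. Below, "with high probability" refers to this order of limits. Set
$$\eta=K^{-1/2},\qquad S_0=K_1K^2,\qquad16R=S/K,\qquad r=16R/K_1 .$$
Take $\alpha\le1/4$ so small that $S_0^\alpha\le1+\eta$. Let $m=m_{16R}$ and $t=mR/20$.

By (2) and (7), $u_S\le(1+C\eta)m$. Hence $u_s\le(1+C\eta)m$ for $s\ge r/K$, and $u_s\le2(r/s)^{1/4}m$ for $s\le r$. In the box $B=Q_q(8R)$ we have $\|U_s^*\|\le(16R/s)^{1/2}u_s$. Summing over $s$, and applying (2) to the $r$-squares, we obtain
$$\|\Theta\|\le CK_1^{-1/2}mR,\qquad\|(U_r^*-m)_+\|\le CK_1^{1/2}\eta m.\tag{8}$$
Since $C_1am\le t/2$, it follows that $\|\Omega_q\|\le t$ and that $\Omega_q\le t$ with high probability.

Let $p$ attain the maximum defining $m$, and let $(F,\phi)$ attain $M_p(B)$. Take a packing of $w^F-|\nabla\phi|$. Averaging (3) over the $r$-squares gives
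$$\operatorname*{avg}_b\Big[|v_b-mp|^2+\tfrac14\Lambda(b)^2\Big]\le\operatorname*{avg}_bU(b)^2-2mM_p(B)+m^2 .$$
The right side has expectation at most $u_r^2-m^2\le C\eta m^2$. By Markov's inequality, with high probability every $r$-square satisfies
$$|v_b-mp|+\Lambda(b)\le CK_1\eta^{1/4}m.\tag{9}$$

Lemma 2, applied to level curves, shows that $\phi$ varies by at most $C\Theta$ within an $r$-square. The components of $rv_b$ are differences between averages of $\phi$ on opposite sides of $b$. Summing these differences along a row and a column yields
$$|\phi(x)-\phi(z)-mp\cdot(x-z)|\le C\big[\Theta+rm+R\max_b|v_b-mp|\big].$$
For a path $P$ from $x$ to $z$, Eq. (1) gives $w^F(P)\ge|\phi(x)-\phi(z)|-D(x,z)$, where $D$ refers to the packing. By (4), (8) and (9), with high probability all paths in $B$ therefore obey
$$w^F(P)\ge m|p\cdot(x-z)|-t.\tag{10}$$
By lattice symmetry, the same holds with high probability for a second state $F'$ and the perpendicular direction $p'$.

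On $F+F'$ the weights $w^F$ and $w^{F'}$ are opposite. Adding the two versions of (10) shows that any path in $F+F'$ has $d(x,z)\le2t/m=R/10$. The components of $F+F'$ that meet $Q_q(4R)$ thus avoid the border of $B$, and their union $N$ has no odd vertices. Both states are conservative, so $N$ has zero weight.

For $P\subset Q_q(4R)$ we then have $w^F(P)=w^{F'}(P+N)$. Hence (10) holds there for $F$ with $p'$ as well, and
$$w^F(P)\ge\tfrac12m\,d(x,z)-t .$$
So $q$ is good with high probability. Finally,
$$\langle e^{\lambda X_q}\rangle\le1+\Pr(q\text{ bad})^{1/2}\big\langle e^{2\lambda(1+\Omega_q/t)}\big\rangle^{1/2}<2$$
for suitable $K_1$ and $K$. ∎

### B. Energy and length of domain walls under the criterion

**Proposition 4.** *There is a universal $\lambda$ such that (6) implies the conclusions of Theorem 1(b), with $t/R$ in place of $\tau$.*

*Proof.* For large $L$, lay a rectangular grid of *nodes* on $G$ that contains $o,o'$ and has spacings in $[a,2a]$. Neighboring nodes form *links*. Let $\pi x$ be a nearest node to $x$, chosen coordinatewise. The map $\pi$ sends edges to links or to single nodes, and it commutes with $\partial$ modulo two.

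A node whose box is not contained in rows $1,\dots,L-1$ is a *rim* node. We declare it bad, and let $\Omega_q$ be the sum of $|J_e|$ within distance $2a$ of it.

*Step 1: moving defects.* Let $V$ be a sum of pairs of points in the box of a non-rim node $q$, the points of each pair being at most $2a$ apart. Suppose that $\partial F+V$ consists of nodes. We claim that some $A$ with $\partial A=V$ has weight $w^F(A)$ at most $\Omega_q$ per pair.

Choose $A$ in the box with least weight. Then $w^{F+A}$ is conservative there, and (1) gives $w^F(A)=-w^{F+A}(A)\le D(V)$. Now apply (5).

In particular, when all defects are nodes, switching the defect status at both ends of a link at $q$ costs at most $\Omega_q$. This is trivially true at rim nodes too.

*Step 2: a reference state.* Let $F^*$ minimize $J(F)+t|\partial F|$ among states whose defects are nodes. Its weights $w^*$ are conservative on $G$. We claim that
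$$F^*=F^q\ \text{ on }Q_q(2R)\quad\text{for every good node }q.\tag{11}$$

Consider $F^*+F^q$ in $Q_q(4R)$. Suppose it contains a path with ends at least $R$ apart. Reversing this path in $F^*$ gains at least $5t$. Moving its ends to nodes costs at most $2t$, and the penalty grows by at most $2t$. This contradicts minimality.

A component that meets $Q_q(2R)$ therefore lies in $Q_q(3R)$, and its odd vertices are defects of $F^*$. Reversing a path between two of them would cost at most $t$ and save $2t$, so there are none. A cycle is excluded by tie-breaking. This proves (11). It follows that the defects of $F^*$ are bad nodes.

*Step 3: pairing the defects.* We must show that these defects can be paired up within sparse regions. To this end we interpolate between the sample $\omega=(J,\zeta)$ and a fixed sample $\omega^0$ in which all non-rim nodes are good.

Color the nodes with a universal number $n$ of colors, so that nodes of equal color are more than $20R$ apart. Give each edge the color of $\pi x$, where $x$ is its left or lower end. Let $\omega^k$ equal $\omega$ on colors $1,\dots,k$ and $\omega^0$ elsewhere. For even $L$, take the grid, the coloring and $\omega^0$ to have period $L/2$.

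First draw $\omega^0$ at random, with independent entries within a period. Each $\omega^k$ then has the original law in every box. By (6) and Markov's inequality, the condition
$$\sum_{k=0}^n\big\langle e^{\lambda X_q(\omega^k)}\big\rangle_\omega\le\Gamma\tag{12}$$
fails at a given non-rim node with probability at most $2(n+1)/\Gamma$.

Each of these events shares variables with at most a universal number $\Delta$ of the others. The Lovász local lemma [15] states that all of them can be avoided with positive probability if each has probability at most $1/[e(\Delta+1)]$. This holds for a universal $\Gamma$ independent of $\lambda$. Fix such an $\omega^0$, and take $\lambda>\ln\Gamma$. The term $k=0$ of (12) then shows that all non-rim nodes are good in $\omega^0$.

Call a node *flawed* if it is bad in some $\omega^k$. Let $F_k^*$ be a reference state for $\omega^k$. By (11), each edge of $F_{k-1}^*+F_k^*$ lies within $2a$ of a flawed node or within $9R$ of a node of color $k$. The odd vertices of this set are flawed nodes.

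If a node $q$ of color $k$ has no flawed node within $10R$, the part of this set in $Q_q(9R)$ is isolated and has no odd vertices. Delete all such parts, sum over $k$, and apply $\pi$. We obtain a set of links with boundary $\partial F^*+\partial F_0^*$, lying within $20R$ of flawed nodes.

The defects of $F_0^*$ lie in the two rims. If each rim holds an even number, put $V_0=\emptyset$ and $\chi_L=1$. Otherwise put $V_0=\{o,o'\}$ and $\chi_L=-1$. This parity equals that of the number of edges of $F_0^*$ between two adjacent middle rows. For even $L$ the number is even, by (11) and periodicity.

In either case $\partial F_0^*+V_0$ can be paired within the rims. We thus have a link set $\Sigma$, within $20R$ of flawed nodes, with
$$\partial\Sigma=\partial F^*+V_0.\tag{13}$$

*Step 4: flawed nodes are sparse.* Put $Y_q=\sum_kX_q(\omega^k)$ off the rim and $Y_q=X_q(\omega)$ on it. Then $\Omega_q\le t(1+Y_q)$, and $Y_q\ge1$ at flawed nodes. For a node set $\mathcal A$, let $Y(\mathcal A)$ be the sum of $Y_q$ over nodes within $25R$ of $\mathcal A$. It follows that
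$$\sum\nolimits'(t+\Omega_q)\le Ct\,Y(\mathcal A),\tag{14}$$
where the sum runs over nodes of $\mathcal A$ within $25R$ of a flawed node.

Boxes of equal color are disjoint. By Hölder's inequality and (12), any set $\mathcal N$ of non-rim nodes satisfies
$$\Big\langle\exp\Big[\frac{\lambda}{n(n+1)}\sum_{q\in\mathcal N}Y_q\Big]\Big\rangle\le\Gamma^{|\mathcal N|}.$$
There are at most $L^2C^j$ connected sets of $j$ nodes. Given $\epsilon>0$, a union bound with $\lambda$ large therefore shows that, with probability at least $1-e^{-\kappa L}$,
$$Y_{\text{non-rim}}(\mathcal A)\le\epsilon|\mathcal A|\quad\text{for all connected }\mathcal A\text{ with }|\mathcal A|\ge L/(4a).\tag{15}$$
The constants below do not depend on $\lambda$, so $\epsilon$ and then $\lambda$ can be chosen universal.

*Step 5: weights of long excitations.* Let $A$ be a forest. Suppose that its odd vertices, with at most two exceptions, are nodes within $20R$ of flawed nodes. Let $\mathcal A$ be the image of its vertex set under $\pi$. We claim that
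$$w^*(A)\ge t\,[\,c|\mathcal A|-CY(\mathcal A)-C\,].\tag{16}$$

Split $A$ into paths between odd vertices. Cut each path into pieces, starting a new piece whenever the distance from the current starting point reaches $R$. Call a piece *regular* if it reaches this distance and starts at a point $x$ with $\pi x$ good. Let there be $N$ regular pieces, and let $A'$ be the rest of $A$.

Fix a packing of $w^*$ on $G$. By (11) a regular piece has weight at least $5t$, and by (5) each of its ends $x$ has $D(x,\pi x)\le t$.

The vertices of $A'$ project to within $3R$ of a bad node or of $\partial A$. Thus (14) covers all but boundedly many of these projections. Each link occurs at most once in the mod-two image $\pi A'$. Hence (1) and (5) give
$$-w^*(A')\le\sum_{x\in\partial A'}D(x,\pi x)+\sum_{qq'\in\pi A'}D(q,q')\le2tN+Ct[Y(\mathcal A)+1].$$
Therefore $w^*(A)\ge3tN-Ct[Y(\mathcal A)+1]$. Since $|\mathcal A|\le C[N+Y(\mathcal A)+1]$, Eq. (16) follows.

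*Step 6: the energy.* Put $V_1=V_0+\{o,o'\}$. Let $F_i$ be the ground state with defects $V_i$, so that $\chi_L\delta E=2J(F_1)-2J(F_0)$. The sets $A_i=F_i+F^*$ are forests, by tie-breaking.

By (13), the multigraph formed by $A_1$ and $\Sigma$ has exactly the odd vertices $o,o'$, so it contains a simple path between them. Take a subpath that stays at least $40R$ from both boundaries, with ends $x$ and $z$ within $41R$ of the lower and upper boundary. Let $P$ be its edges, $\Sigma'$ its links, and $\mathcal A$ the projection of its vertices. Then $\mathcal A$ is connected, $|\mathcal A|\ge L/(4a)$, and no rim node contributes to $Y(\mathcal A)$.

Now modify $F_1$ in three moves:

1. Reverse $P$, which gains $w^*(P)$.
2. Reverse vertical segments from $x$ and $z$ to the boundaries, continued along zero edges to $o$ and $o'$.
3. Remove the defects $\partial\Sigma'$ link by link, using Step 1.

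The resulting state has defects $V_0$, so it costs at least $J(F_0)$. By (14) and (16),
$$J(F_1)-J(F_0)\ge t\,[\,c|\mathcal A|-CY(\mathcal A)-C\,]-82R\max_e|J_e| .$$
By (15) and the Gaussian tails, this exceeds $ctL/R$ except with exponentially small probability.

*Step 7: the length.* Consider the component of $o$ in $A_0\cup A_1\cup\Sigma$. It contains the DW $A_0+A_1$. Now let $A_0',A_1',\Sigma'$ denote its three parts, and $\mathcal A$ its projection.

Reverse $A_0'$ in $F_0$ and remove $\partial\Sigma'$. The result again has defects $V_0$, so optimality gives $w^*(A_0')\le CtY(\mathcal A)$. The sets $A_0$ and $A_1$ agree outside the component, so $w^*(A_1')\le w^*(A_0')+|\delta E|/2$. Applying (16) to both forests and (14) to the links yields
$$|\mathcal A|\le C\,[\,|\delta E|/t+Y(\mathcal A)+1\,].$$

On the event (15), the non-rim part of $Y(\mathcal A)$ can be absorbed on the left. The sum of $Y_q$ over all rim nodes has mean $O(L)$, and $\langle|\delta E|\rangle\le2L\langle|J|\rangle$. Finally, $l\le Ca^2|\mathcal A|$, and $l\le2L^2$ on the exceptional event. Hence $\langle l\rangle=O(L)$. ∎

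### C. Scaling behavior at fixed disorder

We now prove Theorem 1. Take $\lambda$ from Proposition 4, and take $\alpha,S_0$ from Proposition 3 applied with $2\lambda$.

Given $s$, let $S\le s$ maximize $S^\alpha u_S$, so that (7) holds. If $S\ge S_0$, the two propositions give $\tau\ge cu_S\ge cu_s$. If $S<S_0$, then $s^\alpha u_s\le2u_1\le4\|J\|$. In either case,
$$u_s\le C(\tau+\|J\|s^{-\alpha}).\tag{17}$$

Take a packing for whichever of $F_p,F_{ap}$ has the higher cost. The DW has weight $-|\delta E|/2$ in that state, so (1) gives $|\delta E|\le2D(o,o')$. Cover the segment from $o$ to $o'$, except its two end edges, by boundedly many squares of side between $L/8$ and $L/4$. Apply Lemmas 1 and 2 in each square, with $r$ equal to $1/64$ of the side. This gives
$$\|\delta E\|\le CL\sum_{s\le L}(s/L)^{1/2}u_s.\tag{18}$$
The end edges and bounded values of $L$ are covered by the term $u_1\ge\|J\|/2$. Inserting (17) proves part (a).

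Equation (18) also gives $\tau\le C\lim_su_s$. If $\tau>0$, then $s^\alpha u_s$ is unbounded. Some $S\ge S_0$ thus satisfies (7), and $u_S\ge c\tau$. Propositions 3 and 4 give part (b). ∎

### D. Scaling behavior close to the critical point

It remains to prove Theorem 2.

*Part (a).* Let $\tau(g)>0$. By Sec. III C, $\langle e^{2\lambda X_q}\rangle_g<2$ for some $r,a,t$. Let $\xi(g)$ be the smallest $R$ for which this happens.

For $N$ bonds, the likelihood ratio of the laws at $g'$ and $g$ has second moment
$$e^{N(\mu-\mu')^2}\qquad\text{or}\qquad\Big[1+\frac{(\rho-\rho')^2}{\rho(1-\rho)}\Big]^N,\tag{19}$$
where $0<\rho<1$. By the Cauchy–Schwarz inequality, (6) holds at $g'$ whenever $|g-g'|\,\xi(g)\le c'$. So the stiff phase contains a neighborhood of $g$.

Next fix a large $L$. As $\rho\to1$ we have $\delta E\to2L$ in probability. As $\mu\to\infty$ we have $\delta E/\mu\to2L$, while $\|J\|/\mu$ stays bounded. By Theorem 1(a), this is incompatible with $\tau=0$.

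For $\rho\le1/2$ or $\mu\le0.67$, the law of $J$ contains a symmetric component of weight at least $1/2$. In Model II this component is the minimum of the densities of $J$ and $-J$, with weight $2\Pr(J<0)$. By self-duality of bond percolation, the bonds drawn from it contain a dual path between the two boundaries with probability at least $1/2$. Reversing their signs along this path preserves the law and reverses $\delta E$. Hence $\Pr(\delta E\le0)\ge1/4$, and Theorem 1(b) forces $\tau=0$.

*Part (b).* Openness gives $\tau(g_{\rm c})=0$. Letting $K\to\infty$ in (2) shows that $\lim_{s'}u_{s'}\le m_s$ for every $s$. Choose $s$ of order $|g-g_{\rm c}|^{-1}$. Then (18), (19) and (17) give
$$\tau(g)\le Cm_s(g)\le C'u_s(g_{\rm c})\le C'|g-g_{\rm c}|^\alpha .$$
Since (6) fails at $g_{\rm c}$, part (a) also yields $\xi(g)\ge c'/|g-g_{\rm c}|$. This is the bound $\nu\ge1$ of Chayes, Chayes, Fisher and Spencer [16], whose change-of-measure argument we have followed. Here it applies to a length that is finite exactly in the stiff phase.

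*Part (c).* With the other bonds fixed, for almost every $J_e$ the derivative $\partial\,\delta E/\partial J_e$ is $\pm2$ if $e$ lies on the DW, and $0$ otherwise.

Both bond laws satisfy $\mathrm{Var}f\le C\langle f'^2\rangle$, with the derivative evaluated on the Gaussian component. For Model II this is the Gaussian Poincaré inequality. For Model I, with $\langle\cdot\rangle_0$ the standard Gaussian average,
$$\mathrm{Var}f\le(1-\rho)\langle[f-f(1)]^2\rangle_0\le C(1-\rho)\langle f'^2\rangle_0 .$$
The last step follows from the Gaussian case on comparing both $f(1)$ and $\langle f\rangle_0$ with the mean of $f$ over $[0,1]$. The Efron–Stein inequality [14] now gives $\mathrm{Var}\,\delta E\le C\langle l\rangle=O(L)$. ∎

## IV. Summary

We have shown that ground-state DWs in the planar random-bond Ising model fall into two classes separated by a gap in the stiffness exponent. For both models of Ref. [2], the whole stiff phase has
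$$\theta_1=1,\qquad d_{\rm f}=1,\qquad\theta_2\le1/2 .$$
Estimates of $d_{\rm f}$ above one in this phase are therefore finite-size effects, and the relation $d_{\rm f}-1=3/[4(3+\theta)]$ holds nowhere in it. At every other parameter value, including the critical point, $\theta_1,\theta_2\le1-\alpha$. The tension nevertheless vanishes continuously there, and the associated length diverges with $\nu\ge1$.

Several questions remain open. Our $\alpha$ is very small, so the bound is far from the measured values $0.15$ and $-0.28$. We have not shown that the exponents are constant in the SG phase. Nor have we proved that the stiff phase is a single interval, or that it coincides with the phase of nonzero magnetization, although the data of Ref. [2] support both statements. The theorems hold at every boundary point of the stiff phase and rely on neither.
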